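\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\bs}[1]{\boldsymbol{#1}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\loc}{\mathrm{loc}}

\begin{document}
\title[Soliton resolution near multi-solitons]{Soliton resolution and phase portrait near multi-solitons\\ of the cubic Klein-Gordon equation}
\author{Claude}
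\date{Autonomous unpublished manuscript}

\begin{abstract}
We describe all solutions of the focusing cubic Klein-Gordon equation in $\R^{1+3}$ that start near a non-colliding multi-soliton. Each of them either blows up in finite time or resolves into a subfamily of the solitons and a free wave. The radiation may have large energy, and solitons of opposite signs may have the same velocity. Near any solution that resolves into $N$ solitons with distinct velocities, we construct a bi-Lipschitz chart in which the global solutions fill an orthant, whose faces record the surviving solitons. Finally, we show that all $(2^N+1)^2$ combinations of past and future behavior occur.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

We study the focusing cubic Klein-Gordon equation
\begin{equation}\label{eq:nkg}
\partial_t^2u-\Delta u+u-u^3=0,\qquad (t,x)\in\R^{1+3},
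\end{equation}
for real data $\bs u=(u,\partial_tu)$ in $\cH=H^1\times L^2$. Its solitons are unstable, so most solutions that start near a sum of solitons do not stay near it. In this paper we determine what these solutions do, and how the possible outcomes are arranged in $\cH$.

\subsection{Motivation}

Let $Q$ be the positive radial solution of $-\Delta Q+Q=Q^3$, and let $E_0$ be its energy. For $|\beta|<1$ put $\gamma=(1-|\beta|^2)^{-1/2}$, let $\Lambda_\beta$ be the dilation by $\gamma$ in the direction of $\beta$, and set
\[
Q_\beta(x)=Q(\Lambda_\beta x),\qquad \bs Q_\beta=(Q_\beta,-\beta\cdot\nabla Q_\beta).
\]
The solutions $\sigma Q_\beta(x-y-\beta t)$, $\sigma=\pm1$, are the \emph{solitons}. We call $(\sigma,\beta)$ the \emph{label} of the soliton.

The soliton resolution conjecture predicts that global solutions split into traveling waves and a free wave. For \eqref{eq:nkg} it is open. Below the energy $E_0$, solutions blow up or scatter, by Payne-Sattinger \cite{PS} and Ibrahim-Masmoudi-Nakanishi \cite{IMN}. Slightly above $E_0$, Nakanishi-Schlag \cite{NS1,NS2} found three behaviors in each time direction, and hence nine sets of solutions.

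Solutions with several solitons were constructed by C\^ote-Mu\~noz \cite{CMu}. Chen-Jendrej \cite{CJ1} established Strichartz estimates for the linearized problem. In \cite{CJ2} they deduced that a solution which \emph{stays} close to $N$ well-separated solitons with distinct velocities converges to $N$ solitons and a free wave. These solutions form a manifold of codimension $N$, so they are exceptional. Off the manifold, a soliton may blow up, or it may collapse into radiation with energy of order one. This radiation later reaches the other solitons, each of which is exponentially unstable.

The closest written result on this situation concerns the equation with damping, where radiation decays exponentially. There Ishizuka-Nakanishi \cite{IN}, building on \cite{CMYZ}, divided a neighborhood of two solitons of opposite signs into five sets. For Klein-Gordon equations as in \cite{CJ2}, a classification of the data in an open neighborhood of multi-solitons has been announced in a seminar abstract of Chen \cite{Ch}, which reports on joint works with Jendrej and Nakanishi. We know of no written account, so we cannot compare hypotheses. Overlap with Theorems \ref{thm:res} and \ref{thm:corner} in the case of distinct velocities is likely. The abstract does not mention equal velocities, large radiation or two-sided dynamics.

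\subsection{Basic setting and main results}

Let $S(t)$ be the free Klein-Gordon flow on $\cH$. A \emph{free wave} is a function $r$ with $\bs r(t)=S(t)\bs r(0)$. A solution \emph{blows up} if its forward lifespan is finite, and is \emph{global} otherwise.

\begin{defn}
A global solution $u$ is an \emph{$N$-soliton solution}, $N\ge0$, if there are pairwise distinct labels $(\sigma_j,\beta_j)$, paths $y_j$ with $\dot y_j\to\beta_j$ and $|y_j-y_k|\to\infty$ for $j\ne k$, and $\bs\psi_+\in\cH$, such that
\[
\lim_{t\to\infty}\Big\|\bs u(t)-\sum_{j=1}^N\sigma_j\bs Q_{\beta_j}(\cdot-y_j(t))-S(t)\bs\psi_+\Big\|_{\cH}=0 .
\]
If $N=0$ we say that $u$ \emph{scatters}.
\end{defn}

The labels are determined by $u$, since free waves tend to zero in $L^6$. Two solitons may have the same velocity, provided that their signs are opposite. We then call them a \emph{pair}.

\begin{thm}[Soliton resolution]\label{thm:res}
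Fix pairwise distinct labels $(\sigma_j,\beta_j)$, $1\le j\le N$, and $\vartheta,A,\varepsilon>0$. There exist $\eta,\rho>0$ with the following property. Suppose that
\begin{equation}\label{eq:sep}
|y_j-y_k+t(\beta_j-\beta_k)|\ge\rho+\vartheta|\beta_j-\beta_k|\,|t|\qquad(j\ne k)
\end{equation}
for all $t\ge0$, and that
\begin{equation}\label{eq:data}
\bs u(0)=\sum_{j=1}^N\sigma_j\bs Q_{\beta_j}(\cdot-y_j)+\bs r(0),\qquad \|\bs r(0)\|_{\cH}\le A,\qquad\|r\|_{L^2([0,\infty);L^6)}\le\eta,
\end{equation}
where $r$ is a free wave. Then either $u$ blows up, or there is a set $J=J(u)\subset\{1,\dots,N\}$ such that $u$ is a $|J|$-soliton solution with labels $(\sigma_j,\beta_j^+)$, $j\in J$, where $|\beta_j^+-\beta_j|<\varepsilon$.
\end{thm}

We always take $\varepsilon$ smaller than half of every nonzero $|\beta_j-\beta_k|$, so that $J(u)$ is unique. By the Strichartz estimate, \eqref{eq:data} covers a full ball of $\cH$. For the two solitons of a pair, \eqref{eq:sep} asks only that $|y_j-y_k|\ge\rho$. They may therefore approach each other slowly and bounce.

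\begin{cor}\label{cor:open}
The set of data whose solution blows up, or is an $N$-soliton solution for some $N\ge0$, is open in $\cH$. The labels of a global solution starting near an $N$-soliton solution $u_*$ are close to a subfamily of the labels of $u_*$.
\end{cor}

The next theorem contains no assumption on the size of the radiation or on the behavior of $u_*$ at finite times.

\begin{thm}[Phase portrait]\label{thm:corner}
Let $u_*$ be an $N$-soliton solution with pairwise distinct velocities, $N\ge1$. There are a neighborhood $\mathcal U$ of $\bs u_*(0)$ in $\cH$, a closed subspace $\cH'$ of codimension $N$, and a bi-Lipschitz map
\[
(\Phi_1,\dots,\Phi_N,\Phi'):\mathcal U\to\R^N\times\cH'
\]
onto a neighborhood of $0$, sending $\bs u_*(0)$ to $0$, such that for data in $\mathcal U$:
\begin{enumerate}
\item if $\Phi_j>0$ for some $j$, then the solution blows up;
\item otherwise it is global, and its solitons are those indexed by $\{j:\Phi_j=0\}$.
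\end{enumerate}
\end{thm}

Thus the $N$-soliton solutions with distinct velocities form a Lipschitz submanifold of $\cH$ of codimension $N$. It lies in the boundary of the corresponding manifold for every smaller $N$, and in the boundary of the blow-up set.

In each time direction, Theorem \ref{thm:res} leaves $2^N+1$ \emph{outcomes}: blow-up, or a set $J$.

\begin{thm}[$(2^N+1)^2$ sets]\label{thm:sets}
Fix pairwise distinct labels $(\sigma_j,\beta_j)$ and $\vartheta>0$. For every small $\eta>0$ there is $\rho>0$ such that the following holds. If \eqref{eq:sep} holds for all $t\in\R$, then every solution with
\[
\Big\|\bs u(0)-\sum_j\sigma_j\bs Q_{\beta_j}(\cdot-y_j)\Big\|_{\cH}<\eta
\]
has one of the $2^N+1$ outcomes in each time direction, and all $(2^N+1)^2$ combinations occur.
\end{thm}

The hypothesis holds for $y_j=Lz_j$ and $L$ large, whenever the lines $t\mapsto(t,z_j+t\beta_j)$ are disjoint. For $N=1$ we recover the nine sets of \cite{NS2} near a soliton. Near the dipole $Q(\cdot-y_1)-Q(\cdot-y_2)$, which is the configuration of \cite{IN}, there are $25$ sets.

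\begin{rem}
We do not treat collisions at bounded distance, solitons with identical labels (which attract each other), or excited states. Theorem \ref{thm:corner} is not claimed for pairs.
\end{rem}

\subsection{Main ideas}

The first ingredient is a local energy decay estimate which makes no reference to the unstable modes. An unstable eigenvalue is not on the real frequency axis, so it shows up only as a boundary term near the final time. Iterating the estimate backwards shows that the deviation from the multi-soliton is exponentially concentrated near the time when it becomes visible. The comparison of a curved trajectory with a straight one goes back to Beceanu \cite{Bec} and was developed for Klein-Gordon equations in \cite{NS2,CJ1}. Here it is carried out with the explicit fundamental solution, and distinct velocities are not needed.

Second, we pass to the limit at that time. Each soliton is replaced by a solution on its unstable manifold, whose fate is known from \cite{NS1}. After a further delay there are fewer solitons, and the new radiation is again small in $L^2_tL^6_x$. This allows an induction on $N$. For a pair, the interaction is integrable in time because repulsion makes the radial velocity almost monotone.

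Third, we compare two solutions in which the $j$th soliton survives. The other solitons may collapse at unrelated times, and may be more unstable than the $j$th one. However, they all have the same growth rate in \emph{proper} time, and a signal between diverging solitons is redshifted. This gives a weight, increasing along causal curves, for which only the $j$th soliton is unstable. We conclude by compactness and a Liouville lemma, a scheme familiar from Martel-Merle \cite{MM}.

\subsection{Outline of the paper}

Section \ref{sec:prelim} collects facts on the flow and on one soliton. Section \ref{sec:local} proves local energy decay. Theorem \ref{thm:res} and Corollary \ref{cor:open} are proved in Section \ref{sec:multi}. Section \ref{sec:diff} contains the difference estimate, and Section \ref{sec:portrait} the proofs of Theorems \ref{thm:corner} and \ref{thm:sets}.

\subsection{Notations}

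Bold letters denote pairs of functions, and the same letter in ordinary type denotes the first component. We write $\|\cdot\|$ for the norm of $\cH$ and $\|\cdot\|_p$ for that of $L^p(\R^3)$. We put $\la x\ra=(1+|x|^2)^{1/2}$, $\cD=\sqrt{1-\Delta}$, $\Box=\partial_t^2-\Delta$ and
\[
\omega(\bs f,\bs g)=\int(f_2g_1-f_1g_2)\,dx .
\]
For $p=(\beta,y)$ we write $\bs Q(p)=\bs Q_\beta(\cdot-y)$. Constants may depend on the labels, on $\vartheta$ and on $A$. The sets of data with global, scattering and blow-up solutions are $\cG$, $\cS$ and $\cB$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Linear estimates}

We use the Strichartz and dispersive estimates (see \cite{KT,IMN,NS2})
\begin{equation}\label{eq:str}
\|r\|_{L^p(\R;L^6)}\lesssim\|\bs r(0)\|\quad(2\le p\le\infty),\qquad\|S(t)\bs Z\|_{L^\infty\times L^\infty}\lesssim\la t\ra^{-3/2}.
\end{equation}
Here $r$ is a free wave, and $\bs Z$ is any translate of an element of a bounded set of Schwartz pairs. Let $\zeta(s)$ be the first component of $S(s-t)\bs Z$, and let $\chi\in C_c^\infty(t,t+1)$ have integral one. Since $\omega(\bs r(s),S(s-t)\bs Z)$ is constant in $s$,
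\begin{equation}\label{eq:avg}
|\omega(\bs r(t),\bs Z)|=\Big|\iint r\,(\chi'\zeta+2\chi\partial_s\zeta)\,dx\,ds\Big|\lesssim\|r\|_{L^2([t,t+1];L^6)} .
\end{equation}

A sequence of free waves $r_n$ is \emph{vanishing} if $\bs r_n(0)$ is bounded in $\cH$ and $r_n\to0$ in $L^2([0,\infty);L^6)$. Then $r_n\to0$ in $L^p([0,\infty);L^6)$ for $2\le p<\infty$. By \eqref{eq:avg}, $\bs r_n(t_n,\cdot+x_n)\rightharpoonup0$ for all $t_n\ge0$ and $x_n$. By Rellich's theorem, $\|\la x-y\ra^{-2}r_n(t)\|_2\to0$ uniformly in $t\ge0$ and $y$.

\subsection{The nonlinear flow}

The energy $E=\frac12\|\bs u\|^2-\frac14\|u\|_4^4$ and the momentum $P=-\int\partial_tu\,\nabla u$ are conserved. The following facts are standard, see \cite{IMN,NS2,NS3}.
\begin{enumerate}
\item[(F1)] The equation is locally well posed in $\cH$, for a time depending only on the norm of the data. The flow maps are locally bi-Lipschitz, and the speed of propagation is at most one.
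\item[(F2)] For each $A$ there is $\eta>0$ such that data satisfying \eqref{eq:data} with $N=0$ scatter, with $\|u\|_{L^2L^6}\to0$ as $\eta\to0$. In particular $\cS$ is open. A global solution bounded in $\cH$ scatters if and only if $u\in L^4((0,\infty)\times\R^3)$.
\item[(F3)] A sequence of solutions bounded in $L^\infty_t\cH$ has a subsequence converging to a solution, weakly in $\cH$ at each time and locally uniformly in time in $L^p_{\loc}$, $p<6$.
\item[(F4)] Let $u$ be a solution on $\R\times\R^3$, and let $\tilde u$ be its Lorentz transform to the frame with velocity $\beta$. Then $\tilde u$ is a solution in $C(\R;\cH)$ with energy $\gamma(E-\beta\cdot P)$, and $\tilde u$ scatters if and only if $u$ does.
\end{enumerate}
For (F4), recall that outside a cone $|x|\le|t|+R$ the solution agrees with a small scattering solution. A tilted hyperplane meets this cone in a bounded set, and the $L^4$ norm is Lorentz invariant.

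The next bound is due to Cazenave \cite{Caz}.

\begin{lem}\label{lem:caz}
If $u$ is global, then $\sup_{t\ge0}\|\bs u(t)\|\le C(\|\bs u(0)\|)$, with $C$ locally bounded. Hence $\cG$ is closed and $\cB$ is open.
\end{lem}

\begin{proof}
The function $z=\|u\|_2^2$ satisfies $z''=6\|\partial_tu\|_2^2+2\|u\|_{H^1}^2-8E$. Suppose that $z>4E$ and $z'>0$ at some time. This persists, and $zz''\ge\frac32(z')^2$. Then $z^{-1/2}$ is concave and decreasing, so it vanishes in finite time, which is impossible. Thus $z\le\max(z(0),4E)$.

Together with $z''\ge-8|E|$, this bounds $|z'|$ on $[0,\infty)$. Integrating the identity for $z''$ bounds $\int_t^{t+1}\|\bs u\|^2$ uniformly in $t$. Since $\frac d{dt}\|\bs u\|^2\lesssim\|\bs u\|^4$, Gronwall's lemma on intervals of length two gives the bound. The last assertion follows from (F1).
\end{proof}

\begin{lem}\label{lem:super}
Let $U_1,\dots,U_N$ be solutions on $[0,M]$, let $|x_j^n-x_k^n|\to\infty$ for $j\ne k$, and let $r_n$ be vanishing. Let $u_n$ be solutions such that
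\[
\bs z_n(t):=\bs u_n(t)-\sum_j\bs U_j(t,\cdot-x_j^n)-\bs r_n(t)
\]
tends to $0$ in $\cH$ at $t=0$. Then $u_n$ exists on $[0,M]$ for large $n$, and $\bs z_n\to0$ in $C([0,M];\cH)$.
\end{lem}

\begin{proof}
The terms of $(\Box+1)z_n$ that do not contain $z_n$ are $o(1)$ in $L^1_tL^2_x$. So $\|\bs z_n(t)\|\le o(1)+C\int_0^t(\|\bs z_n\|+\|\bs z_n\|^3)$, and Gronwall's lemma applies.
\end{proof}

\subsection{Spectral theory}

We have $Q(x)\simeq\la x\ra^{-1}e^{-|x|}$, all derivatives of $Q$ are $O(Q)$, and $-Q'(|x|)\simeq Q(x)$ for $|x|\ge1$. The operator $\mathbf L=-\Delta+1-3Q^2$ has one negative eigenvalue $-\nu^2$, which is simple and has a radial eigenfunction $\phi>0$. Its kernel is spanned by $\nabla Q$. It has no eigenvalue in $(0,1]$ and no resonance at $1$; this was proved by Costin-Huang-Schlag \cite{CHS} for radial functions and by Li-Yang \cite{LY} in general. Above $1$, the equation $\mathbf L\psi=\mu^2\psi$ has no nonzero outgoing or incoming solution \cite{Agm}.

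Differentiating $P(\bs Q(p))=E_0\gamma\beta$ in $p$ gives
\begin{equation}\label{eq:mass}
\omega(\partial_y\bs Q,\partial_y\bs Q)=0,\qquad\omega(\partial_\beta\bs Q,\partial_y\bs Q)=E_0\gamma\Lambda_\beta^2 .
\end{equation}
In particular the $6\times6$ matrix $\omega(\partial_p\bs Q,\partial_p\bs Q)$ is invertible.

Put $\nu_\beta=\nu/\gamma$ and, as in \cite{CMu,CJ1},
\[
Y^\pm_\beta=e^{\mp\gamma\nu\beta\cdot x}\phi(\Lambda_\beta x),\qquad\bs Y_\beta^\pm=\big(Y_\beta^\pm,(\pm\nu_\beta-\beta\cdot\nabla)Y^\pm_\beta\big).
\]
These functions decay exponentially, and $e^{\pm\nu_\beta t}\bs Y^\pm_\beta(x-\beta t)$ solve
\begin{equation}\label{eq:lin}
\Box v+v=3Q_\beta^2(x-\beta t)\,v .
\end{equation}
A computation gives $\omega(\bs Y^+_\beta,\bs Y^-_\beta)=2\nu\|\phi\|_2^2$. The soliton itself solves \eqref{eq:lin} with the source $-2Q_\beta^3$. Pairing it with the decaying solution gives $\nu_\beta\,\omega(\bs Q_\beta,\bs Y^-_\beta)=2\int Q_\beta^3Y_\beta^->0$. We can thus define the \emph{unstable coordinate}
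\[
a_\beta(\bs f)=\frac{\omega(\bs f,\bs Y_\beta^-)}{\omega(\bs Q_\beta,\bs Y^-_\beta)} .
\]
Let $e^{t\mathcal L}$ be the flow of \eqref{eq:lin} in the variable $x-\beta t$. Let $\Pi$ be the projection onto $\ker a_\beta$ along $\bs Y^+_\beta$; it commutes with this flow.

\begin{lem}\label{lem:growth}
For $t\ge0$ one has $\|e^{t\mathcal L}\Pi\|\lesssim1+t$ and $\|e^{t\mathcal L}\|\lesssim e^{\nu_\beta t}$.
\end{lem}

\begin{proof}
The flow conserves the quadratic form
\[
\mathfrak q(\bs f)=\|f_2+\beta\cdot\nabla f_1\|_2^2+\gamma^{-1}\la\mathbf L\tilde f,\tilde f\ra,\qquad\tilde f=f_1\circ\Lambda_\beta^{-1},
\]
whose polarization is $\pm\omega(\mathcal L\bs f,\bs g)$. This form has one negative direction, and its kernel $K$ is spanned by the stationary solutions $\nabla\bs Q_\beta$. On the span of $\bs Y^\pm_\beta$ it has signature $(1,1)$. So on the invariant complement $\{\omega(\cdot,\bs Y_\beta^\pm)=0\}$, which is $\mathfrak q$-orthogonal to that span, it is nonnegative with kernel $K$. Being a compact perturbation of a coercive form, it controls $\operatorname{dist}(\cdot,K)^2$ there. For $\bs f$ in this complement, $e^{t\mathcal L}\bs f$ therefore stays at distance $O(\|\bs f\|)$ from $K$. Hence $(e^{\mathcal L}-1)e^{t\mathcal L}\bs f=O(\|\bs f\|)$, and the growth is at most linear.
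\end{proof}

\begin{lem}\label{lem:liouville}
Let $\Box v+v=Vv$ with $V\in L^\infty_tL^3_x$, and put $V_0=3Q_\beta^2(x-\beta t)$.
\begin{enumerate}
\item Suppose that $\|V(t)-V_0(t)\|_3\to0$ as $t\to-\infty$, and that $\|\bs v(t)\|\lesssim e^{\kappa t}$ for $t\le0$ with $\kappa>\nu_\beta$. Then $v=0$.
\item Suppose that $V=V_0$, and that $\|\bs v(t)\|\lesssim e^{\kappa t}$ for $t\ge0$ with $0<\kappa<\nu_\beta$. Then $a_\beta(\bs v(0))=0$. If the bound holds for all $t\in\R$, then $v=0$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose $\kappa'\in(\nu_\beta,\kappa)$. By Lemma \ref{lem:growth} and Gronwall's lemma, $\|\bs v(t)\|\lesssim e^{\kappa'(t-s)}\|\bs v(s)\|$ for $s<t\ll0$. Let $s\to-\infty$.

(2) In the moving frame, $e^{-\nu_\beta t}a_\beta(\bs v(t))$ is constant and tends to zero. Then $\|\bs v(t)\|\lesssim(1+t-s)\|\bs v(s)\|$, and we let $s\to-\infty$.
\end{proof}

\subsection{Solutions near one soliton}

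We use two results on the nonlinear dynamics.
\begin{enumerate}
\item[(D1)] A solution with $E<E_0$ either blows up or scatters \cite{PS,IMN}.
\item[(D2)] A radial solution converging to $(Q,0)$ in $\cH$ as $t\to-\infty$ is either $Q$, or blows up, or scatters \cite[Theorem 1.2]{NS1}.
\end{enumerate}
We say that a solution $U$ on $\R\times\R^3$ \emph{emanates} from a soliton if their distance in $\cH$ is $O(e^{ct})$ as $t\to-\infty$, for some $c>0$. The following lemma belongs to the theory of \cite{NS2}. We derive it from (D1) and (D2).

\begin{lem}\label{lem:fate}
\begin{enumerate}
\item The solution with data $\lambda\bs Q_\beta$ scatters if $0<\lambda<1$, and blows up if $\lambda>1$.
\item A solution on $\R\times\R^3$ that emanates from a soliton is either that soliton or scatters.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Put $f=u(t)\circ\Lambda_\beta^{-1}$ and $s=\|f\|_4^2$. The sharp Sobolev inequality $\|f\|_{H^1}^2\ge2\sqrt{E_0}\,s$ gives
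\[
E_0>(2\lambda^2-\lambda^4)E_0=\gamma(E-\beta\cdot P)\ge\tfrac12\|f\|_{H^1}^2-\tfrac14s^2\ge\sqrt{E_0}\,s-\tfrac14s^2 .
\]
So $s$ never equals $2\sqrt{E_0}$, while $s(0)=2\lambda^2\sqrt{E_0}$. If $\lambda<1$, then $s$ is bounded and $u$ is global. If $\lambda>1$, then $s$ is bounded below and $u$ cannot scatter.

It remains to see that $u$ scatters whenever it is global. Since $u(-t,-x)=u(t,x)$, it then exists on $\R\times\R^3$. Its Lorentz transform is global and has energy less than $E_0$. So $u$ scatters, by (D1) and (F4).

(2) We may assume that the soliton is $Q_\beta(x-\beta t)$. Let $\tilde U(t',x')$ be the solution in the rest frame of the soliton. We claim that $\tilde U$ emanates from $Q$.

The difference $z=U-Q_\beta(x-\beta t)$ satisfies $\|\bs z(t)\|+\|(\Box+1)z(t)\|_2\lesssim e^{ct}$ for $t\le0$. Fix a small $c_1>0$. By Duhamel's formula from $-\infty$ and the energy estimate on spacelike hyperplanes, the energy of $z$ on the part of $\{t'=\tau\}$ where $t\le-c_1|\tau|$ is exponentially small as $\tau\to-\infty$. On the remaining part we have $|x'|\ge(1+c_2)|\tau|$, hence $|x|\ge|t|+R$ with $R\simeq|\tau|$. The restriction of $\bs U(-R/4)$ to $|x|\ge R/2$ is exponentially small in $R$. By finite speed of propagation, $U$ agrees in $|x|\ge|t|+R$ with an exponentially small global solution. The soliton is also exponentially small there, and the claim follows.

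Let $v$ be the difference of $\tilde U$ and one of its rotations. Then $v$ decays exponentially at $-\infty$ and solves $\partial_t^2v+\mathbf Lv=Wv$ with $\|W(t)\|_3\lesssim e^{ct}$. Since $\phi$ is radial, $\Pi\bs v=\bs v$. By Lemma \ref{lem:growth},
\[
\|\bs v(t)\|\lesssim\int_{-\infty}^t(1+t-s)e^{cs}\|\bs v(s)\|\,ds ,
\]
so $v=0$. Thus $\tilde U$ is radial and global, and we conclude by (D2) and (F4).
\end{proof}

\section{Local energy decay}\label{sec:local}

\subsection{Free estimates along timelike curves}

For $t>0$ the operator $\cD^{-1}\sin(t\cD)$ is convolution with
\begin{equation}\label{eq:kernel}
K(t,x)=\frac{\delta(t-|x|)}{4\pi t}-\frac{J_1(\tau)}{4\pi\tau}\mathbf 1_{|x|<t},\qquad\tau=\sqrt{t^2-|x|^2},
\end{equation}
where $J_1$ is the Bessel function.

\begin{lem}\label{lem:free}
Let $y,\tilde y:\R\to\R^3$ have Lipschitz constant at most $v<1$. Put $w=\la x-y(t)\ra^{-2}$ and $\tilde w=\la x-\tilde y(t)\ra^{-2}$. Then, with constants depending only on $v$,
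\begin{gather}
\|w(t)\cos((t-s)\cD)w(s)\|_{L^2\to L^2}+\|w(t)\cD^{-1}\sin((t-s)\cD)w(s)\|_{L^2\to L^2}\lesssim\la t-s\ra^{-3/2},\label{eq:ptw}\\
\Big\|\tilde w(t)\int_{-\infty}^{t-M}\cD^{-1}\sin((t-s)\cD)\,wF(s)\,ds\Big\|_{L^2_{t,x}}\lesssim\la M\ra^{-1/2}\|F\|_{L^2_{t,x}}\qquad(M\ge0),\label{eq:tail}\\
\Big\|\int S(-s)(0,wF(s))\,ds\Big\|\lesssim\|F\|_{L^2_{t,x}} .\label{eq:dual}
\end{gather}
Moreover $\bs g(t)=\int_0^tS(t-s)(0,wF)\,ds$ satisfies $\|\bs g\|_{L^\infty\cH}+\|g\|_{L^3L^6}\lesssim\|F\|_{L^2_{t,x}}$.
\end{lem}

\begin{proof}
For \eqref{eq:ptw} we may assume $t-s\ge1$. Cut each weight at distance $(1-v)(t-s)/4$ from its center. The outer parts are $O((t-s)^{-2})$. Between the inner parts, the kernels $K$ and $\partial_tK$ are evaluated where $|x|\le\frac{1+v}2(t-s)$, so they are $O((t-s)^{-3/2})$. Since $w(t)\in L^2$, the Hilbert-Schmidt bound gives \eqref{eq:ptw}.

The square of the left side of \eqref{eq:dual} is $\iint\la\cos((t-s)\cD)wF(s),wF(t)\ra\,ds\,dt$. So \eqref{eq:dual} follows from \eqref{eq:ptw}. The last assertion follows from \eqref{eq:dual}, \eqref{eq:str} and the Christ-Kiselev lemma \cite{CK}.

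It suffices to prove \eqref{eq:tail} for $M\ge1$. Fix $(t,x)$ and $z\in\R^3$. The function $d(s)=t-s-|x-z-y(s)|$ has derivative at most $-(1-v)$. Where $d>0$ and $t-s\ge M$, we have $\tau^2\ge d\max(d,M)$. Since $|J_1(\tau)/\tau|\lesssim\tau^{-3/2}$,
\[
\int_{-\infty}^{t-M}|K|(t-s,x-z-y(s))\,ds\lesssim\frac1M+\int_0^\infty\big(\xi\max(\xi,M)\big)^{-3/4}d\xi\lesssim M^{-1/2}.
\]
Integrate against $\la z\ra^{-4}dz$. This shows that the kernel $|K|\mathbf 1_{t-s\ge M}$ maps $w^2$ to a function bounded by $CM^{-1/2}$. The same holds for its transpose and $\tilde w^2$. Schur's test gives \eqref{eq:tail}.
\end{proof}

\subsection{One potential on a straight line}

For $p=(\beta,y)$ define
\[
O(p)\bs f=\big(\la x\ra^{-2}f_1(\cdot+y),\ \omega(\bs f,\partial_\beta\bs Q(p))\big)\in L^2\times\R^3,\qquad I(p)f=(0,3Q_\beta^2\la x\ra^2f)(\cdot-y).
\]
Let $\iota f=(f,0)\in L^2\times\R^3$. Set $\cT_\beta(t)=O(\beta,\beta t)S(t)I(\beta,0)$ for $t\ge0$, and $\cT_\beta(t)=0$ for $t<0$. By \eqref{eq:str},
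\begin{equation}\label{eq:obs}
|\omega(S(t)(0,F),\partial_\beta\bs Q(p))|\lesssim\la t\ra^{-3/2}\|F\|_1
\end{equation}
uniformly in $y$. Together with \eqref{eq:ptw} this gives $\|\cT_\beta(t)\|\lesssim\la t\ra^{-3/2}$.

\begin{lem}\label{lem:frozen}
For $f\in L^2(\R;L^2)$ one has $\|f\|_{L^2(\R;L^2)}\lesssim\|\iota f-\cT_\beta*f\|_{L^2(\R;L^2\times\R^3)}$.
\end{lem}

\begin{proof}
For $t\ge0$ the operators $\cT_\beta(t)$ are compact and depend continuously on $t$ in norm. So $\widehat\cT(\lambda)=\int_0^\infty e^{-i\lambda t}\cT_\beta(t)\,dt$ is compact, is continuous in $\lambda\in\R$, and tends to $0$ at infinity. By Plancherel's theorem and compactness, it suffices to show that $\iota-\widehat\cT(\lambda)$ is injective for each real $\lambda$.

Suppose that $\iota f=\widehat\cT(\lambda)f$, and put $\psi=\la x\ra^2f$. For $\operatorname{Im}\lambda<0$, the operator $\int_0^\infty e^{-i\lambda t}e^{t\beta\cdot\nabla}\cD^{-1}\sin(t\cD)\,dt$ has symbol $(\la\xi\ra^2-(\lambda-\beta\cdot\xi)^2)^{-1}$. Completing the square, as in \cite[Section 3]{CJ1}, we find that it is convolution with
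\[
\gamma\,e^{-i\gamma^2\lambda\beta\cdot x}\,\frac{e^{-\sqrt{1-\gamma^2\lambda^2}\,|\Lambda_\beta x|}}{4\pi|\Lambda_\beta x|}.
\]
We can let $\operatorname{Im}\lambda\to0$, because $Q_\beta^2$ decays exponentially. Define $\tilde\psi(\Lambda_\beta x)=e^{i\gamma^2\lambda\beta\cdot x}\psi(x)$ and $\mu=\gamma\lambda$. The first component of the equation becomes
\[
\tilde\psi=(-\Delta+1-(\mu-i0)^2)^{-1}(3Q^2\tilde\psi).
\]
By the spectral properties of $\mathbf L$, either $\psi=0$, or $\lambda=0$ and $\psi=\mathbf c\cdot\nabla Q_\beta$ for a constant vector $\mathbf c$.

In the latter case $\bs v(t)=\mathbf c\cdot\nabla\bs Q_\beta(\cdot-\beta t)$ solves \eqref{eq:lin}. Write Duhamel's formula for $\bs v$ on $[-T,0]$, pair it with $\partial_\beta\bs Q_\beta$, and let $T\to\infty$ using \eqref{eq:str}. This shows that the second component of $\widehat\cT(0)f$ equals $\omega(\mathbf c\cdot\nabla\bs Q_\beta,\partial_\beta\bs Q_\beta)$. It vanishes by assumption, so $\mathbf c=0$ by \eqref{eq:mass}.
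\end{proof}

\subsection{Several moving potentials}

Given parameters $p_j(t)=(b_j(t),y_j(t))$, we write
\[
Q_j=Q_{b_j}(\cdot-y_j),\qquad V_j=3Q_j^2,\qquad w_j=\la x-y_j\ra^{-2},\qquad\|h\|_{\loc}^2=\sum_j\|w_jh\|_2^2 .
\]

\begin{prop}\label{prop:led}
Fix velocities $\beta_1,\dots,\beta_N$, not necessarily distinct. There are $\varepsilon_0,\rho_0,M>0$ with the following property. Suppose that on $[0,T]$
\[
|b_j-\beta_j|+|\dot y_j-\beta_j|\le\varepsilon_0,\qquad|y_j-y_k|\ge\rho_0\quad(j\ne k).
\]
Let $r$ be a free wave, and let $\bs h\in C([0,T];\cH)$ satisfy $\omega(\bs h,\partial_\beta\bs Q(p_j))=0$ for all $j$ and
\[
\bs h(t)=\bs r(t)+\int_0^tS(t-s)\Big[\Big(0,\sum_j(V_jh+w_jF_j)\Big)+\bs G\Big]ds .
\]
Then, with a constant independent of $T$,
\[
\Big(\int_0^T\|h\|_{\loc}^2\Big)^{1/2}\lesssim\|r\|_{L^2([0,\infty);L^6)}+\|\bs G\|_{L^1\cH}+\sum_j\|F_j\|_{L^2_{t,x}}+\Big(\int_{(T-M)_+}^T\|h\|_{\loc}^2\Big)^{1/2}.
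\]
\end{prop}

\begin{proof}
Let $f_j(t)=\la x\ra^{-2}h(t,\cdot+y_j(t))$ on $[0,T]$, extended by zero. Applying $O(p_j(t))$ to the equation gives
\[
\iota f_j(t)-\sum_k\int_0^t\cT_{jk}(t,s)f_k(s)\,ds=\varrho_j(t),\qquad\cT_{jk}(t,s)=O(p_j(t))S(t-s)I(p_k(s)).
\]
The $L^2(0,T)$ norm of $\varrho_j$ is bounded by the first three terms on the right side of the claim. For $\bs r$ this follows from \eqref{eq:avg}. For $\bs G$ it follows from the same bound, \eqref{eq:str} and Minkowski's inequality. For $F_k$ we use \eqref{eq:tail} and \eqref{eq:obs}.

By \eqref{eq:tail} and \eqref{eq:obs}, the parts $t-s\ge M$ of $\cT_{jk}$ and of $\cT_{\beta_j}$ have norm $O(M^{-1/2})$ on $L^2_t$. Now fix $M$ and let $0\le t-s\le M$. For $k\ne j$, finite speed of propagation shows that $\|\cT_{jk}(t,s)\|\to0$ uniformly as $\rho_0\to\infty$. Next, $|y_j(t)-y_j(s)-\beta_j(t-s)|\le\varepsilon_0M$, the operator $\cD^{-1}\sin(t\cD)$ maps $L^2$ to $H^1$, and $\bs Q(p)$ is smooth in $p$. So $\|\cT_{jj}(t,s)-\cT_{\beta_j}(t-s)\|\to0$ uniformly as $\varepsilon_0\to0$. Choosing $\varepsilon_0,\rho_0$ in terms of $M$, we obtain
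\[
\|\iota f_j-\cT_{\beta_j}*f_j\|_{L^2(0,T)}\lesssim\|\varrho_j\|_{L^2(0,T)}+M^{-1/2}\sum_k\|f_k\|_{L^2}.
\]
On the rest of the line, $f_j=0$ and
\[
\|\cT_{\beta_j}*f_j\|_{L^2(T,\infty)}\lesssim\|f_j\|_{L^2(T-M,T)}+M^{-1/2}\|f_j\|_{L^2}.
\]
Apply Lemma \ref{lem:frozen}, sum over $j$, and take $M$ large.
\end{proof}

\section{Analysis of the multi-soliton problem}\label{sec:multi}

Fix pairwise distinct labels and $\vartheta>0$. A sequence of \emph{global} solutions $u_n$ is \emph{admissible} if
\[
\bs u_n(0)=\sum_j\sigma_j\bs Q_{\beta_j}(\cdot-y_j^n)+\bs r_n(0),
\]
where $r_n$ is vanishing and the $y_j^n$ satisfy \eqref{eq:sep} for $t\ge0$ with $\rho=\rho_n\to\infty$. By Lemma \ref{lem:caz}, such a sequence is bounded in $L^\infty([0,\infty);\cH)$.

\begin{prop}\label{prop:seq}
Let $u_n$ be admissible. After extraction of a subsequence, there is a set $J$ such that the following hold.
\begin{enumerate}
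\item Each $u_n$ is a $|J|$-soliton solution with labels $(\sigma_j,\beta_j^n)$, $j\in J$, and $\beta_j^n\to\beta_j$.
\item Let $t_n\to\infty$. After a further extraction, there are points $x_j^n=y_j^n+\beta_jt_n+o(t_n)$ and solutions $U_j$ on $\R\times\R^3$ such that
\[
u_n(t_n+t,x)-\sum_jU_j(t,x-x_j^n)\to0\quad\text{in }L^2_{\loc}(\R;L^6).
\]
Each $U_j$ is zero or emanates from a soliton with label $(\sigma_j,\beta_j)$. For $j\in J$ it is such a soliton.
\end{enumerate}
\end{prop}

We argue by induction on $N$; the case $N=0$ is (F2). Below, $\delta>0$ is a small fixed number. The symbol $o(1)$ refers to $n\to\infty$ and is uniform in time. We often omit the index $n$.

\subsection{Modulation}

We write
\[
\bs u=\sum_j\sigma_j\bs Q(p_j(t))+\bs h,\qquad\bs h=\bs r+\bs g,\qquad\omega(\bs h,\partial_p\bs Q(p_j))=0 .
\]
By \eqref{eq:mass}, \eqref{eq:avg} and the implicit function theorem, this is possible at $t=0$ with $p_j(0)=(\beta_j,y_j^n)+o(1)$ and $\bs g(0)=o(1)$. The parameters continue as $C^1$ functions as long as $\bs g$ and $b_j-\beta_j$ are small and the solitons are far apart. Set
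\[
m_j=(\dot b_j,\dot y_j-b_j),\qquad X(t)=\Big(\int_0^t\|h\|_{\loc}^2\Big)^{1/2},\qquad Y(t)=\|\bs g\|_{L^\infty([0,t];\cH)}+\|g\|_{L^3([0,t];L^6)} .
\]
Let $T_n\in(0,\infty]$ be the supremum of the times $T$ such that $X(T)<\delta$ and
\begin{equation}\label{eq:boot}
Y(T)+\|m\|_{L^1(0,T)}+\|m\|_{L^\infty(0,T)}\le\delta^{1/2},\qquad|y_j-y_k|\ge\rho_0\ \text{ on }[0,T]\quad(j\ne k).
\end{equation}
Here $\rho_0$ is a large constant, at least the one in Proposition \ref{prop:led}, and $\delta$ is chosen after $\rho_0$. We work on $[0,T_n)$. There \eqref{eq:sep} gives $|y_j(t)-y_k(t)|\ge\rho_n/2+ct$ whenever $\beta_j\ne\beta_k$.

With $R=\sum\sigma_jQ_j$, the equation for $\bs h$ is
\begin{gather}
\partial_t\bs h=\Big(h_2,\ \Delta h-h+\sum_jV_jh+\mathcal N\Big)-\sum_j\sigma_j\,m_j\cdot\partial_p\bs Q(p_j),\label{eq:h}\\
\mathcal N=\Big(R^3-\sum_j\sigma_jQ_j^3\Big)+3\Big(R^2-\sum_jQ_j^2\Big)h+3Rh^2+h^3 .\notag
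\end{gather}
Let $\bs Z_j$ be any of the six components of $\partial_p\bs Q(p_j)$. Differentiating the traveling wave equation in $p$ shows that these components span an invariant subspace for the linearized flow around the $j$th soliton. Hence, when we differentiate $\omega(\bs h,\bs Z_j)=0$ in time, the terms coming from that flow cancel. We are left with
\begin{equation}\label{eq:mod}
\sum_k\sigma_k\,\omega(m_k\cdot\partial_p\bs Q(p_k),\bs Z_j)-\omega(\bs h,m_j\cdot\partial_p\bs Z_j)=\int\Big(\mathcal N+\sum_{k\ne j}V_kh\Big)Z_j\,dx .
\end{equation}
The matrix on the left is a small perturbation of an invertible block diagonal matrix. Put
\[
\mathfrak e(t)=\|h\|_{\loc}^2+\|h\|_{\loc}\|h\|_6^2+e^{-c(\rho_n+t)} .
\]
The last term bounds all interactions between solitons with $\beta_j\ne\beta_k$.

For a pair $\{j,k\}$ put $\Lambda=\Lambda_{\beta_j}$ and
\[
d=|\Lambda(y_j-y_k)|,\qquad q=Q_j(y_k)+Q_k(y_j).
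\]
We have $|\Lambda_{b_j}x|=(1+O(\delta^{1/2}))|\Lambda x|$ and $Q(x+x')\lesssim Q(x)\la x'\ra e^{|x'|}$. Therefore, for every fixed $C$,
\begin{equation}\label{eq:q}
e^{-10d/9}\lesssim q\lesssim e^{-8d/9},\qquad\|Q_j^2Q_k\|_2\lesssim q,\qquad\la x-y_j\ra^CQ_jQ_k\lesssim e^{-4d/5}.
\end{equation}
In particular, the terms of $\mathcal N$ and of \eqref{eq:mod} that contain $Q_jQ_kh$ or $V_kh\,Z_j$ are bounded by $e^{-8d/5}+\|h\|_{\loc}^2$. Note that $e^{-8d/5}\ll q$ when $\rho_0$ is large. Thus \eqref{eq:mod} gives
\begin{equation}\label{eq:m}
|m_j|+|m_k|\lesssim q+\mathfrak e\quad\text{for a pair},\qquad|m_j|\lesssim\mathfrak e\quad\text{if $j$ belongs to no pair}.
\end{equation}

\subsection{Analysis of the pairs}

\begin{lem}\label{lem:pair}
For each pair and $t<T_n$,
\[
e^{-10d(t)/9}+\int_0^tq\lesssim o(1)+\Big(\int_0^t\mathfrak e\Big)^{3/5}.
\]
\end{lem}

\begin{proof}
Take $\bs Z_j=\partial_y\bs Q(p_j)$ in \eqref{eq:mod}. The main term of $\mathcal N$ is $3\sigma_kQ_j^2Q_k$, and $\sigma_j\sigma_k=-1$. By \eqref{eq:mass}, \eqref{eq:q} and \eqref{eq:m},
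\[
E_0\gamma\Lambda^2\dot b_j=-\int Q_j^3\nabla Q_k\,dx+O(\epsilon q+\mathfrak e),
\]
where $\epsilon\to0$ as $\rho_0\to\infty$ and $\delta\to0$.

Let $\mathbf n=\Lambda(y_j-y_k)/d$. The region $|x-y_j|>\sqrt d$ contributes $O(\epsilon q)$ to the integral. On its complement,
\[
-\nabla Q_k=|Q'|\big(|\Lambda_{b_k}(x-y_k)|\big)\,(\Lambda\mathbf n+O(\epsilon)).
\]
Hence $\mathbf n\cdot\Lambda\dot b_j\ge c\,Q_k(y_j)-C(\epsilon q+\mathfrak e)$. The same holds for $-\mathbf n\cdot\Lambda\dot b_k$, with $j$ and $k$ exchanged.

Put $\mathcal V=\mathbf n\cdot\Lambda(b_j-b_k)$. The vector $d\,\dot{\mathbf n}$ is the component of $\Lambda(\dot y_j-\dot y_k)$ orthogonal to $\mathbf n$. So $\dot{\mathbf n}\cdot\Lambda(b_j-b_k)\ge-C\epsilon(|m_j|+|m_k|)$. Altogether,
\begin{equation}\label{eq:V}
\dot{\mathcal V}\ge cq-C_1\mathfrak e,\qquad d(s')-d(s)=\int_s^{s'}\mathcal V+O(1),
\end{equation}
where the second relation uses $\|m\|_{L^1}\le1$.

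Let $\ell=|\mathcal V(0)|+C_1\int_0^t\mathfrak e+e^{-d(0)/2}$, so that $\ell\lesssim o(1)+\int_0^t\mathfrak e$. Let $t_*$ be the first time in $[0,t]$ at which $\mathcal V=2\ell$, or $t_*=t$ if there is none. By \eqref{eq:V}, $|\mathcal V|\le2\ell$ on $[0,t_*]$ and $\int_0^{t_*}q\lesssim\ell$.

We claim that $e^{-10d(t_*)/9}\lesssim\ell^2$. If $t_*\ge1/\ell$, then $d=d(t_*)+O(1)$ on $[t_*-1/\ell,t_*]$, and we integrate the lower bound for $q$ over this interval. If $t_*<1/\ell$, then $d(t_*)=d(0)+O(1)$, and we use $e^{-d(0)}\le\ell^2$.

If $t_*<t$, then $\mathcal V\ge\ell$ on $[t_*,t]$. So
\[
\int_{t_*}^tq\lesssim\ell^{-1}e^{-8d(t_*)/9}\lesssim\ell^{3/5}.
\]
This bounds $\int_0^tq$. Finally $d$ is Lipschitz, so $e^{-10d(t)/9}\lesssim o(1)+\int_0^tq$.
\end{proof}

\subsection{Bootstrap estimates}

Write \eqref{eq:h} in the form of Proposition \ref{prop:led}. We take $w_jF_j=3\sigma_jQ_jh^2$, and put the modulation terms and the rest of $\mathcal N$ into $\bs G$. The term $S(t)\bs g(0)=o(1)$ is included in the free wave. On $[0,t]$ we have
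\[
\|h\|_{L^3L^6}+\|h\|_{L^4L^6}\lesssim Y+o(1),\qquad\int_0^t\mathfrak e\lesssim(X+Y)^2+o(1).
\]
Also $\|F_j\|_2\lesssim\|h\|_6^2$ and $\|\bs G\|\lesssim\sum q+\mathfrak e+\|h\|_6^3$, the sum being over the pairs. Lemma \ref{lem:pair} then gives
\begin{equation}\label{eq:source}
\|\bs G\|_{L^1\cH}+\sum_j\|F_j\|_{L^2_{t,x}}+\|m\|_{L^1}\lesssim o(1)+(X+Y)^{6/5}.
\end{equation}
By \eqref{eq:str} and Lemma \ref{lem:free}, $Y\lesssim o(1)+X+(X+Y)^{6/5}$. Hence
\begin{equation}\label{eq:Y}
Y(t)\lesssim X(t)+o(1),\qquad\|m\|_{L^1(0,t)}+e^{-10d(t)/9}\lesssim X(t)^{6/5}+o(1).
\end{equation}
Since $\|h\|_{\loc}\lesssim Y+o(1)$ and $\|h\|_6\lesssim1$, we also get $|m|\lesssim\delta^{24/25}+o(1)$ from \eqref{eq:q} and \eqref{eq:m}. These bounds improve \eqref{eq:boot} for small $\delta$ and large $n$. Therefore either $T_n=\infty$ or $X(T_n)=\delta$.

Moreover $X(t)^2\lesssim o(1)+\int_0^t(X^2+o(1))$, so Gronwall's lemma shows that $T_n\to\infty$.

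We now apply Proposition \ref{prop:led} on $[0,t]$ and absorb the term $X^{6/5}$. For $t\ge M$ this gives
\[
X(t)^2\le o(1)+C\big(X(t)^2-X(t-M)^2\big),
\]
that is, $X(t-M)^2\le(1-C^{-1})X(t)^2+o(1)$. Iterating backwards and using \eqref{eq:Y}, we obtain the main estimate
\begin{equation}\label{eq:main}
X(t)+Y(t)+\|m\|_{L^1(0,t)}+\sum_j|b_j(t)-\beta_j|\lesssim\delta e^{-c(T_n-t)}+o(1)\qquad(0\le t<T_n).
\end{equation}
The exponential is absent if $T_n=\infty$. In particular $y_j(t_n)=y_j^n+\beta_jt_n+o(t_n)$ whenever $t_n\to\infty$ and $t_n\le T_n$.

After extraction, either $T_n=\infty$ for all $n$, or $T_n<\infty$ for all $n$. Suppose the former. By \eqref{eq:source}, $b_j(t)$ has a limit $\beta_j^n=\beta_j+o(1)$. By \eqref{eq:dual} and \eqref{eq:source}, $S(-t)\bs h(t)$ converges in $\cH$. For each pair $q\in L^1$, so $d\to\infty$. Then $m\to0$ by \eqref{eq:m}. This proves part (1) of Proposition \ref{prop:seq} with $J=\{1,\dots,N\}$. Part (2) follows from \eqref{eq:main} with $x_j^n=y_j(t_n)$.

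\subsection{Analysis at the exit time}

Suppose now that $T_n<\infty$.

\emph{Step 1: the solitons are far apart at time $T_n$.} Only pairs need an argument. Fix $M'$. By \eqref{eq:main}, $|d(T_n)-d(T_n-M')|\lesssim1+o(1)$, with a constant independent of $M'$. By \eqref{eq:Y} and \eqref{eq:main}, $\liminf_nd(T_n-M')\ge cM'-C$. Since $M'$ is arbitrary, $d(T_n)\to\infty$.

\emph{Step 2: the profiles.} By (F3), after extraction $u_n(T_n+t,y_j(T_n)+x)$ converges to a solution $U_j$ on $\R\times\R^3$. By Arzel\`a-Ascoli, we may also assume that the parameters $(b_j(T_n+t),y_j(T_n+t)-y_j(T_n))$ converge to some $\bar p_j(t)$, locally uniformly for $t\le0$. The radiation and the other solitons tend weakly to zero. So \eqref{eq:main} gives, for $t\le0$,
\begin{equation}\label{eq:profile}
\|\bs U_j(t)-\sigma_j\bs Q(\bar p_j(t))\|\lesssim\delta e^{ct},\qquad\omega\big(\bs U_j(t)-\sigma_j\bs Q(\bar p_j(t)),\partial_p\bs Q(\bar p_j(t))\big)=0 .
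\end{equation}
It also shows that $\bar p_j(t)-(\beta_j,\beta_jt)$ converges exponentially, as $t\to-\infty$, to some $(0,\xi_j)$. Thus $U_j$ emanates from $\sigma_jQ_{\beta_j}(x-\xi_j-\beta_jt)$. Let $J_1$ be the set of $j$ for which $U_j$ is this soliton. By Lemma \ref{lem:fate}, for $k\notin J_1$ the solution $U_k$ scatters to some $S(t)\bs\psi_k$.

\emph{Step 3: $J_1\ne\{1,\dots,N\}$.} Let $j\in J_1$, so that $\bs U_j(t)=\sigma_j\bs Q(p'(t))$. By \eqref{eq:profile}, $|p'-\bar p_j|\lesssim\delta$ and $\omega(\bs Q(p')-\bs Q(\bar p_j),\partial_p\bs Q(\bar p_j))=0$. Then \eqref{eq:mass} forces $p'=\bar p_j$. Hence $\|w_jh(T_n+t)\|_2\to0$ for each $t\le0$, by Rellich's theorem. If this held for all $j$, then $X(T_n)-X(T_n-M')\to0$ for each $M'$. For large $M'$ this contradicts $X(T_n)=\delta$ and \eqref{eq:main}.

\emph{Step 4: strong convergence.} We claim that, locally uniformly in $t\in\R$,
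\begin{equation}\label{eq:strong}
\bs z_n(t):=\bs u_n(T_n+t)-\sum_j\bs U_j(t,\cdot-y_j(T_n))-\bs r_n(T_n+t)\to0\quad\text{in }\cH .
\end{equation}
By \eqref{eq:main} and \eqref{eq:profile}, $\limsup_n\|\bs z_n(-M')\|\lesssim e^{-cM'}$. Let $W_n=\sum_jU_j(t,\cdot-y_j(T_n))$ and $\chi_n=u_n(T_n+t)-W_n$. Then
\[
(\Box+1)z_n=\Big(W_n^3-\sum_jU_j^3(t,\cdot-y_j(T_n))\Big)+3W_n^2\chi_n+3W_n\chi_n^2+\chi_n^3 .
\]
The function $\chi_n$ is bounded in $H^1$, and tends to zero in $L^4_{\loc}$ around each point $y_j(T_n)$. Approximating $U_j$ in $L^6$ by compactly supported functions, we see that the first three terms are $o(1)$ in $L^1([-M',M'];L^2)$. The last one is bounded by $o(1)+C\|z_n\|_{L^3L^6}^3$. For large $M'$, the Strichartz estimate and a continuity argument give
\[
\limsup_n\|\bs z_n\|_{L^\infty([-M',M'];\cH)}\lesssim e^{-cM'},
\]
with a constant independent of $M'$. This proves \eqref{eq:strong}.

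\subsection{Conclusion}

Choose $M_n\to\infty$ so slowly that $\bs z_n(M_n)\to0$. Then
\[
\bs u_n(T_n+M_n)=\sum_{j\in J_1}\sigma_j\bs Q_{\beta_j}(\cdot-\hat y_j^n)+\hat{\bs r}_n(0),\qquad\hat y_j^n=y_j(T_n)+\xi_j+\beta_jM_n,
\]
where
\[
\hat{\bs r}_n(0)=\bs r_n(T_n+M_n)+\sum_{k\notin J_1}S(M_n)\bs\psi_k(\cdot-y_k(T_n))+o(1).
\]
The free waves $\hat r_n$ are vanishing, by \eqref{eq:str}. The points $\hat y_j^n$ satisfy \eqref{eq:sep} with some $\hat\rho_n\to\infty$. For pairs this is Step 1. Otherwise it follows from $\hat y_j^n=y_j^n+\beta_j(T_n+M_n)+o(T_n)$.

So $u_n(T_n+M_n+\cdot)$ is admissible, with fewer solitons by Step 3. The induction hypothesis gives part (1) of Proposition \ref{prop:seq}, with $J\subset J_1$.

For part (2), we may assume that $t_n-T_n$ has a limit in $[-\infty,\infty]$. If the limit is $-\infty$, we use \eqref{eq:main}. If it is finite, we use \eqref{eq:strong}. If it is $+\infty$, we choose $M_n\le(t_n-T_n)/2$ and apply the induction hypothesis, taking the zero profile for $k\notin J_1$. The set $J$ does not depend on the choice of $M_n$, because the labels are determined by the solution. This proves Proposition \ref{prop:seq}.

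\begin{proof}[Proof of Theorem \ref{thm:res}]
Counterexamples with $\eta=1/n$ and $\rho=n$ would form an admissible sequence. This contradicts Proposition \ref{prop:seq}(1).
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:open}]
The set $\cB$ is open by Lemma \ref{lem:caz}. Let $u_*$ be an $N$-soliton solution. For large $T$, the data $\bs u_*(T)$ and all nearby data satisfy \eqref{eq:sep} and \eqref{eq:data}, with the labels of $u_*$, $y_j=y_j(T)$, $\vartheta=1$ and $A=\|\bs\psi_+\|+1$. Apply Theorem \ref{thm:res} and (F1).
\end{proof}

\section{Analysis of the difference of two solutions}\label{sec:diff}

In this section the velocities are pairwise distinct, and the initial time is a large number $L$. Given centers $y_k$, we put
\[
a_k(\bs f)=\sigma_k\,a_{\beta_k}(\bs f(\cdot+y_k)).
\]

\begin{prop}\label{prop:cone}
Given $A,\varepsilon>0$, there is $\eta>0$ with the following property. Let $L\ge1/\eta$ and $|y_k-L\beta_k|\le\eta L$ for all $k$. Let $u,\tilde u$ be global solutions whose data at time $L$ both have the form \eqref{eq:data} with these centers. If $j\in J(u)\cap J(\tilde u)$, then
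\[
|a_j(\tilde{\bs u}(L)-\bs u(L))|\le\varepsilon\|\tilde{\bs u}(L)-\bs u(L)\| .
\]
\end{prop}

\subsection{A weight adapted to the $j$th soliton}

Let $\gamma_k$ be the Lorentz factor of $\beta_k$. Suppose that $k\ne l$, $0\le s\le t$, $t>0$ and $|t\beta_l-s\beta_k|\le t-s$. Then $s/\gamma_k<t/\gamma_l$, by the reverse triangle inequality in Minkowski space. By homogeneity and compactness, there is $0<\epsilon<\min_k(1-|\beta_k|)$ such that, for $k\ne l$ and $0\le s\le t$,
\begin{equation}\label{eq:redshift}
|t\beta_l-s\beta_k|\le t-s+\epsilon(s+t)\quad\Longrightarrow\quad s/\gamma_k\le(1/\gamma_l-\epsilon)\,t .
\end{equation}
Set $\mu=\nu\epsilon/2$ and
\[
\kappa_j=\nu_{\beta_j}-\mu>0,\qquad\kappa_k=\nu_{\beta_k}+\mu\quad(k\ne j).
\]

\begin{lem}\label{lem:weight}
There is a function $\theta$ on $[L,\infty)\times\R^3$, with Lipschitz constant independent of $L$, such that $\theta(L,\cdot)=0$, $\partial_t\theta\ge|\nabla\theta|+\mu$ almost everywhere, and
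\[
\theta(t,x)=\kappa_k(t-L)\quad\text{whenever }|x-t\beta_k|\le\epsilon t .
\]
\end{lem}

\begin{proof}
Let $s_k(t,x)$ be the unique real solution $s$ of $s+|x-s\beta_k|-\epsilon s=t$. The left side increases in $s$ with slope at least $1-|\beta_k|-\epsilon$. So $s_k$ is Lipschitz, and it is nondecreasing along future causal directions. Put $\kappa_k'=\kappa_k-\mu>0$ and
\[
\theta=\mu(t-L)+\max\Big\{0,\ \max_k\kappa_k'\big(\min(t,s_k)-L\big)\Big\}.
\]
Only the last property needs checking. Let $|x-t\beta_l|\le\epsilon t$. Then $s_l\ge t$, so the $l$th term equals $\kappa_l'(t-L)$. Let $k\ne l$ and suppose that $s=\min(t,s_k)\ge L$. Then the hypothesis of \eqref{eq:redshift} holds, so $\kappa_k's\le\kappa_l't$. Hence
\[
\kappa_k'(s-L)\le\kappa_l'\,\frac ts\,(s-L)\le\kappa_l'(t-L).\qedhere
\]
\end{proof}

\subsection{Proof of Proposition \ref{prop:cone}}

Suppose that the statement fails for sequences $u_n,\tilde u_n,L_n$ with $\eta=1/n$ and a fixed $j$. Counting time from $L_n$, both sequences are admissible. The difference $\zeta_n=\tilde u_n-u_n\ne0$ solves
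\[
\Box\zeta_n+\zeta_n=W_n\zeta_n,\qquad W_n=u_n^2+u_n\tilde u_n+\tilde u_n^2,
\]
and $W_n$ is bounded in $L^\infty_tL^3_x$. Define
\[
\mathcal E_n(t)^2=\int e^{-2\theta}\big(|\partial_t\zeta_n|^2+|\nabla\zeta_n|^2+\zeta_n^2\big)\,dx .
\]
Since $\theta$ is Lipschitz, $\|e^{-\theta}\zeta_n(t)\|_6\lesssim\mathcal E_n(t)$. Since $\partial_t\theta\ge|\nabla\theta|+\mu$, the energy identity gives
\begin{equation}\label{eq:wen}
\mathcal E_n(t)\le e^{-\mu(t-s)}\mathcal E_n(s)+\int_s^t\|e^{-\theta}W_n\zeta_n\|_2\qquad(s\le t).
\end{equation}
The solutions are bounded in $\cH$ and $\theta\ge\mu(t-L_n)$, so $\mathcal E_n(t)\to0$ as $t\to\infty$. Let $\mathcal E_n^*$ be the maximum of $\mathcal E_n$, attained at $t_n$. After extraction we are in one of two cases.

\emph{Case 1: $t_n-L_n$ is bounded.} By \eqref{eq:wen} and Gronwall's lemma, $\mathcal E_n^*\lesssim\mathcal E_n(L_n)=\|\bs\zeta_n(L_n)\|$. Consider
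\[
v_n(t,x)=\zeta_n(L_n+t,y_j^n+x)/\mathcal E_n(L_n).
\]
Each bounded set of $(t,x)$ with $t\ge0$ eventually lies in the region where $\theta=\kappa_jt$. So a subsequence converges locally and weakly to a function $v$ with $\|\bs v(t)\|\lesssim e^{\kappa_jt}$ for $t\ge0$. By Lemma \ref{lem:super}, $v$ solves \eqref{eq:lin} with $\beta=\beta_j$. Lemma \ref{lem:liouville}(2) gives $a_{\beta_j}(\bs v(0))=0$. Since $\bs v_n(0)\rightharpoonup\bs v(0)$ in $\cH$, we get $a_j(\bs\zeta_n(L_n))=o(\|\bs\zeta_n(L_n)\|)$. This contradicts the choice of the sequences.

\emph{Case 2: $t_n-L_n\to\infty$.} Apply Proposition \ref{prop:seq}(2) to both sequences. We obtain profiles $U_k,\tilde U_k$ and centers $x_k^n,\tilde x_k^n=\beta_kt_n+o(t_n)$. We claim that
\begin{equation}\label{eq:claim}
\int_{t_n-1}^{t_n}\|e^{-\theta}W_n\zeta_n\|_2\,dt=o(\mathcal E_n^*).
\end{equation}
Then \eqref{eq:wen} yields $\mathcal E_n^*\le(e^{-\mu}+o(1))\mathcal E_n^*$, a contradiction.

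We have $|W_n|\lesssim u_n^2+\tilde u_n^2$, and by symmetry we consider only $u_n^2$. The remainder in Proposition \ref{prop:seq}(2) contributes $o(\mathcal E_n^*)$, by H\"older's inequality. Each $U_k$ can be approximated in $L^6$ by compactly supported functions. It therefore suffices to show, for each $k$ with $U_k\ne0$, that
\[
v_n(t,x)=\lambda_n^{-1}\zeta_n(t_n+t,x_k^n+x),\qquad\lambda_n=e^{\kappa_k(t_n-L_n)}\mathcal E_n^*,
\]
tends to zero in $L^2_{\loc}$, locally uniformly in $t$.

By Lemma \ref{lem:weight}, after extraction $v_n$ converges in this sense, and in $L^p_{\loc}$ for $p<6$, to a function $v$ with
\[
\|\bs v(t)\|\le e^{\kappa_kt}\qquad(t\in\R).
\]
We may assume that $\lambda_n\to\lambda\in[0,\infty]$. If $\lambda=\infty$, then $v=0$ because $\zeta_n$ is bounded. Otherwise
\[
\Box v+v=(3U_k^2+3\lambda U_kv+\lambda^2v^2)\,v .
\]
As $t\to-\infty$, the potential in this equation approaches in $L^3$ a translate of $3Q_{\beta_k}^2(x-\beta_kt)$.

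If $k\ne j$, then $\kappa_k>\nu_{\beta_k}$, and Lemma \ref{lem:liouville}(1) gives $v=0$.

If $k=j$, then $U_j$ is a soliton. The function $U_j+\lambda v$ is the local limit of $\tilde u_n$ around $(t_n,x_j^n)$. Since $j\in J(\tilde u_n)$, this limit is either zero or a soliton with the same label as $U_j$. But $\lambda\bs v(t)\to0$ as $t\to-\infty$, so the limit is $U_j$ and $\lambda v=0$. Thus $v$ solves a translate of \eqref{eq:lin}. As $0<\kappa_j<\nu_{\beta_j}$, Lemma \ref{lem:liouville}(2) gives $v=0$.

This proves \eqref{eq:claim} and the proposition.\qed

\section{The phase portrait}\label{sec:portrait}

\subsection{Independence of distant solitons}

In the setting of Theorem \ref{thm:res}, let $\Sigma_k$ be the set of data with a global solution $u$ such that $k\in J(u)$. Within any set of data to which the theorem applies,
\begin{equation}\label{eq:Sigma}
\cG\setminus\cS=\bigcup_k\Sigma_k,\qquad\text{and each $\Sigma_k$ is relatively closed.}
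\end{equation}
The second assertion follows from Lemma \ref{lem:caz} and Corollary \ref{cor:open}.

\begin{lem}\label{lem:indep}
Let $y_k^n$ and $r_n$ be as in the definition of an admissible sequence. Let $\bs f_k^n\to\bs f_k$ in $\cH$, where $\|\bs f_k\|$ is small enough, and let
\[
\bs u_n(0)=\sum_k\sigma_k(\bs Q_{\beta_k}+\bs f_k^n)(\cdot-y_k^n)+\bs r_n(0).
\]
Let $U_k$ be the solution with data $\sigma_k(\bs Q_{\beta_k}+\bs f_k)$. Then for large $n$:
\begin{enumerate}
\item if some $U_k$ blows up, then $u_n$ blows up;
\item if all the $U_k$ scatter, then $u_n$ scatters;
\item if $U_k$ scatters, then $\bs u_n(0)\notin\Sigma_k$.
\end{enumerate}
The required smallness depends only on the labels, on $\vartheta$ and on the bound for $\bs r_n(0)$.
\end{lem}

\begin{proof}
If infinitely many $u_n$ are global, then by Lemma \ref{lem:caz} and (F3) their translates converge to global solutions with data $\bs U_k(0)$. This proves (1), and we may now assume that all the $U_k$ are global.

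By Theorem \ref{thm:res} with $N=1$, each $U_l$ either scatters or has one soliton, whose velocity is as close to $\beta_l$ as we wish. Let $J'$ be the set of indices of the second kind, and let $M'$ be large. Up to subtracting a translate of $\sigma_l\bs Q_{\beta_l}$ when $l\in J'$, the free evolution of $\bs U_l(M')$ is small in $L^2([0,\infty);L^6)$. Its energy norm is bounded by Lemma \ref{lem:caz}.

By Lemma \ref{lem:super}, for large $n$ the data $\bs u_n(M')$ satisfy the hypotheses of Theorem \ref{thm:res} for the subfamily $J'$. So $J(u_n)\subset J'$ if $u_n$ is global, which is (3). If $J'$ is empty, (F2) gives (2).
\end{proof}

\subsection{Proof of Theorem \ref{thm:corner}}

We argue by induction on $N$. By (F1), it suffices to construct the chart near $\bs u_*(L)$ for some large $L$. We identify $\bs f\in\cH$ with the data $\bs u_*(L)+\bs f$, and write $B_\eta$ for the ball $\|\bs f\|<\eta$.

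Take $y_k=y_k(L)$ and $\bs e_k=\sigma_k\bs Q_{\beta_k}(\cdot-y_k)$. As $L\to\infty$, the free wave with data $\bs u_*(L)-\sum\bs e_k$ is vanishing, and $a_k(\bs e_l)=\delta_{kl}+o(1)$. So there are bounded vectors $\bs e_l^*$ with $a_k(\bs e_l^*)=\delta_{kl}$. Fix a small $\varepsilon>0$. Choose $\eta$ so that Theorem \ref{thm:res} and Proposition \ref{prop:cone} apply in $B_{3\eta}$ for all large $L$.

\emph{Step 1: the chart.} By Proposition \ref{prop:cone}, the restriction of $a_k$ to $\Sigma_k\cap B_{3\eta}$ is $\varepsilon$-Lipschitz. Extend it to an $\varepsilon$-Lipschitz function $g_k:\cH\to\R$ by McShane's formula. Since $0\in\Sigma_k$, we have $g_k(0)=0$. Put
\[
\Phi_k=a_k-g_k,\qquad\Psi(\bs f)=\bs f-\sum_kg_k(\bs f)\,\bs e_k^* .
\]
For small $\varepsilon$, the map $\Psi$ is a bi-Lipschitz homeomorphism of $\cH$, with $\Psi(0)=0$ and $a_k\circ\Psi=\Phi_k$. The set $\mathcal U=\Psi^{-1}(B_{2\eta})$ satisfies $B_\eta\subset\mathcal U\subset B_{3\eta}$. We take $\cH'=\bigcap\ker a_k$ and $\Phi'=\Psi-\sum\Phi_k\bs e_k^*$. By construction,
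\begin{equation}\label{eq:incl}
\Sigma_k\cap\mathcal U\subset\{\Phi_k=0\}.
\end{equation}

\emph{Step 2: the open orthants.} For $s\in\{\pm1\}^N$ let $\mathcal U_s=\{\bs f\in\mathcal U:s_k\Phi_k>0\text{ for all }k\}$. This set is connected, since its image under $\Psi$ is convex. By \eqref{eq:Sigma} and \eqref{eq:incl}, it is covered by the disjoint open sets $\cS$ and $\cB$. So it lies in one of them.

Let $\delta=\eta/(2\sum\|\bs e_k\|)$ and $\bs f_s=\delta\sum s_k\bs e_k$. Then $\Phi_k(\bs f_s)=\delta s_k+O(\varepsilon\delta)+o(1)$, so $\bs f_s\in\mathcal U_s$ for large $L$. By Lemmas \ref{lem:fate}(1) and \ref{lem:indep}, for large $L$ this point scatters if all $s_k=-1$, and blows up otherwise.

Thus the negative orthant $\mathcal U_-$ scatters, and the other open orthants blow up. Since $\cS$ is open, $\cS\cap\mathcal U=\mathcal U_-$. Since $\cG$ is closed, it contains $\{\Phi_k\le0\text{ for all }k\}$.

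\emph{Step 3: there are no other global solutions.} Let $\bs f\in\cG\cap\mathcal U$. If all $N$ solitons survive, then all $\Phi_k(\bs f)=0$ by \eqref{eq:incl}. Otherwise the solution has fewer than $N$ solitons, with distinct velocities. Either it scatters, or the induction hypothesis applies to it. In both cases $\bs f$ is a limit of points of $\cS$, so all $\Phi_k(\bs f)\le0$.

\emph{Step 4: the faces.} Suppose that $\Phi_j=0$ and $\Phi_k<0$ for all $k\ne j$. Such a point belongs to $\cG\setminus\cS$, hence to $\Sigma_j$ by \eqref{eq:incl}. Since $\Sigma_j$ is closed, it contains the whole face $\{\Phi_j=0,\ \Phi_k\le0\}$. With \eqref{eq:incl}, this completes the proof.\qed

\medskip
When $u_*$ is a single soliton, $\bs u_*(L)$ is a translate of $\bs u_*(0)$ and $|g_1(\bs f)|\le\varepsilon\|\bs f\|$. The proof therefore shows the following. For every $\varepsilon>0$ and all sufficiently small $\bs f$,
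\begin{equation}\label{eq:single}
a_\beta(\bs f)>\varepsilon\|\bs f\|\ \Longrightarrow\ \bs Q_\beta+\bs f\in\cB,\qquad a_\beta(\bs f)<-\varepsilon\|\bs f\|\ \Longrightarrow\ \bs Q_\beta+\bs f\in\cS .
\end{equation}

\subsection{Proof of Theorem \ref{thm:sets}}

The classification is Theorem \ref{thm:res}, applied in both time directions. It remains to realize a prescribed pair of outcomes.

Time reversal maps $\bs Q_\beta$ to $\bs Q_{-\beta}$, and $\bs Y_\beta^+$ to $\bs Y_{-\beta}^-$. So \eqref{eq:single} holds backwards in time with the functional
\[
a_\beta'(\bs f)=\omega(\bs f,\bs Y^+_\beta)/\omega(\bs Q_\beta,\bs Y_\beta^+).
\]
Let $\bs Z_k$ and $\bs Z_k'$ be the multiples of $\bs Y^+_{\beta_k}$ and $\bs Y^-_{\beta_k}$ that form the dual basis to $a_{\beta_k},a'_{\beta_k}$. For $s,s'\in[-\delta,N\delta]^N$ consider the data
\[
\sum_k\sigma_k\big(\bs Q_{\beta_k}+s_k\bs Z_k+s_k'\bs Z_k'\big)(\cdot-y_k).
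\]
Fix $\delta$ so small that they lie in the given ball, and that \eqref{eq:single} applies with $\varepsilon\ll N^{-2}$. By Lemma \ref{lem:indep} and compactness of the parameter set, for large $\rho$ and every $s'$ we have:
\begin{enumerate}
\item[(a)] if some $s_k\ge\delta/N$, the data belong to $\cB$;
\item[(b)] if all $s_k=-\delta$, they belong to $\cS$;
\item[(c)] if $s_k=-\delta$, they do not belong to $\Sigma_k$.
\end{enumerate}
The same holds backwards in time, with $s$ and $s'$ exchanged.

If the prescribed forward outcome is blow-up, let $\Delta=\{(\delta,\dots,\delta)\}$. If it is a set $J$, let $\Delta$ be the $|J|$-dimensional simplex
\[
\Delta=\Big\{s:\ s_k=-\delta\ (k\notin J),\quad s_k\ge-\delta\ (k\in J),\quad\sum_{k\in J}s_k\le\delta\Big\}.
\]
Define $\Delta'$ in the same way from the backward outcome. We regard $\cS$, $\cB$ and $\Sigma_k$ as subsets of $\Delta\times\Delta'$. If $\Delta$ is a point, the forward outcome is the prescribed one everywhere, by (a) or (b).

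Otherwise $\Delta$ has the faces $F_0=\{\sum_{k\in J}s_k=\delta\}$ and $F_k=\{s_k=-\delta\}$, $k\in J$. For $\alpha>0$ define the open sets
\[
\mathcal O_0=\cS,\qquad\mathcal O_k=\big(\cB\cup\{\operatorname{dist}(\cdot,\Sigma_k)<\alpha\}\big)\setminus(F_k\times\Delta')\quad(k\in J).
\]
They cover $\Delta\times\Delta'$, by (b), (c) and \eqref{eq:Sigma}. Each $\mathcal O_k$ is disjoint from $F_k\times\Delta'$; for $k=0$ this is (a).

Take a partition of unity subordinate to this cover, and use its $k$th function as the barycentric coordinate of $\Delta$ that vanishes on $F_k$. Do the same for $\Delta'$ and the backward flow. If a simplex is a point, use the constant map for that factor. We obtain a continuous map of $\Delta\times\Delta'$ to itself which sends each facet into itself. The straight-line homotopy to the identity preserves the boundary, so the map has degree one and is onto.

A preimage of an interior point belongs to all the $\mathcal O_k$, and to all the corresponding backward sets. As it lies in $\cS$, it is not in $\cB$. So it is within distance $\alpha$ of $\Sigma_k$ for each $k\in J$, and likewise backwards in time.

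Let $\alpha\to0$. By compactness and \eqref{eq:Sigma}, we find a point in $\bigcap_{k\in J}\Sigma_k$ that also satisfies the corresponding backward condition. By (c), no other soliton survives. This point has the prescribed outcomes in both time directions.\qed

\begin{thebibliography}{99}

\bibitem{Agm} S. Agmon, Spectral properties of Schr\"odinger operators and scattering theory, Ann. Scuola Norm. Sup. Pisa Cl. Sci. (4) 2 (1975), 151--218.

\bibitem{Bec} M. Beceanu, A critical center-stable manifold for Schr\"odinger's equation in three dimensions, Comm. Pure Appl. Math. 65 (2012), 431--507.

\bibitem{Caz} T. Cazenave, Uniform estimates for solutions of nonlinear Klein-Gordon equations, J. Funct. Anal. 60 (1985), 36--55.

\bibitem{Ch} G. Chen, Dynamics of solutions to Klein-Gordon equations around multi-solitons, seminar abstract, Princeton University, \url{https://www.math.princeton.edu/node/18562}.

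\bibitem{CJ1} G. Chen and J. Jendrej, Strichartz estimates for Klein-Gordon equations with moving potentials, arXiv preprint, 2022.

\bibitem{CJ2} G. Chen and J. Jendrej, Asymptotic stability and classification of multi-solitons for Klein-Gordon equations, arXiv:2301.10279.

\bibitem{CK} M. Christ and A. Kiselev, Maximal functions associated to filtrations, J. Funct. Anal. 179 (2001), 409--425.

\bibitem{CHS} O. Costin, M. Huang and W. Schlag, On the spectral properties of $L_\pm$ in three dimensions, Nonlinearity 25 (2012), 125--164.

\bibitem{CMYZ} R. C\^ote, Y. Martel, X. Yuan and L. Zhao, Description and classification of 2-solitary waves for nonlinear damped Klein-Gordon equations, Comm. Math. Phys. 388 (2021), 1557--1601.

\bibitem{CMu} R. C\^ote and C. Mu\~noz, Multi-solitons for nonlinear Klein-Gordon equations, Forum Math. Sigma 2 (2014), e15.

\bibitem{IMN} S. Ibrahim, N. Masmoudi and K. Nakanishi, Scattering threshold for the focusing nonlinear Klein-Gordon equation, Anal. PDE 4 (2011), 405--460.

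\bibitem{IN} K. Ishizuka and K. Nakanishi, Global dynamics around 2-solitons for the nonlinear damped Klein-Gordon equations, arXiv:2109.03737.

\bibitem{KT} M. Keel and T. Tao, Endpoint Strichartz estimates, Amer. J. Math. 120 (1998), 955--980.

\bibitem{LY} D. Li and K. Yang, On the gap property of a linearized NLS operator, arXiv:2110.14393.

\bibitem{MM} Y. Martel and F. Merle, A Liouville theorem for the critical generalized Korteweg-de Vries equation, J. Math. Pures Appl. 79 (2000), 339--425.

\bibitem{NS1} K. Nakanishi and W. Schlag, Global dynamics above the ground state energy for the focusing nonlinear Klein-Gordon equation, J. Differential Equations 250 (2011), 2299--2333.

\bibitem{NS2} K. Nakanishi and W. Schlag, Global dynamics above the ground state for the nonlinear Klein-Gordon equation without a radial assumption, Arch. Ration. Mech. Anal. 203 (2012), 809--851.

\bibitem{NS3} K. Nakanishi and W. Schlag, \emph{Invariant manifolds and dispersive Hamiltonian evolution equations}, European Mathematical Society, Z\"urich, 2011.

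\bibitem{PS} L. E. Payne and D. H. Sattinger, Saddle points and instability of nonlinear hyperbolic equations, Israel J. Math. 22 (1975), 273--303.

\end{thebibliography}

\end{document}
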